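# Linear conservative noise makes the three-dimensional Euler equations globally well-posed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We perturb the incompressible Euler equations on $\mathbb T^3$ by rotating each Fourier mode with an independent Brownian phase of amplitude $\sigma|k|^r$. This Stratonovich noise is linear and preserves every Sobolev norm. For every $\sigma>0$ and $r\ge 5/4$, the resulting equation is globally well-posed in $H^s$ for every $s\ge0$. Almost surely, smooth data of any size give global smooth solutions. For $r>5/4$, all finite-energy weak solutions with the same datum coincide and conserve energy. The exponent $5/4$ is sharp: no skew-adjoint multiplier noise of lower order gives such a theorem. The positive results also hold for Navier–Stokes, and for certain local differential noises driven by finitely many Brownian motions, or by just one.

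## 1. Introduction

### 1.1 Setting

Let $d\in\{2,3\}$. Give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ its normalized measure, and put $\Lambda=(-\Delta)^{1/2}$. Let $H^s$ be the space of real, mean-zero, divergence-free fields with finite norm $\|\Lambda^s\cdot\|_{L^2}$, and let $H=H^0$. We write $\|\cdot\|_q$ for the $L^q$ norm and $\|\cdot\|=\|\cdot\|_2$. With $\Pi$ the Leray projector, put $B(\phi,\psi)=\Pi\sum_j\partial_j(\phi^j\psi)$. Then
$$|\widehat{B(\phi,\psi)}_k|\le |k|\,\|\phi\|\,\|\psi\|.\tag{1.1}$$

We study
$$du+\big(B(u,u)-\mu\Delta u\big)dt=f\,dt+\sum_jQ_ju\circ dW^j,\qquad u(0)=u_0.\tag{1.2}$$
Here $\mu\ge0$, and $u_0\in H$ and $f\in L^2_{\rm loc}([0,\infty);H)$ are deterministic. The $W^j$ are finitely or countably many independent real Brownian motions. Each $Q_j$ is a skew-adjoint scalar Fourier multiplier with symbol $ih_k^j$, where $h_k=(h_k^j)_j\in\ell^2$ is real and $h_{-k}=-h_k$.

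On its own, the noise multiplies $\hat u_k$ by $e^{ih_k\cdot W_t}$. It neither dissipates nor smooths.

Put $a_k=\frac12|h_k|^2+\mu|k|^2$. A **weak solution** is an adapted, weakly continuous $H$-valued process with $u(0)=u_0$ such that, for every $k\ne0$,
$$d\hat u_k=\big(\hat f_k-\widehat{B(u,u)}_k-a_k\hat u_k\big)dt+i\hat u_k\,h_k\cdot dW.\tag{1.3}$$
No energy inequality and no moment bound are assumed.

For real $L\ge0$, let $P_L$ project onto the modes $|k|_\infty\le L$. Put $P_\infty=I$ and $R_L=I-P_L$. The Galerkin system $(E_n)$ is (1.2) in $P_nH$, with $B,f,u_0$ replaced by $P_nB,P_nf,P_nu_0$. For $n<\infty$ it is a finite-dimensional SDE, globally solvable by the energy identity. The system $(E_\infty)$ is (1.2).

A **triad** is a triple $\mathbf k=(k_1,k_2,k_3)$ of nonzero lattice points with sum zero. Put $\Omega_{\mathbf k}=h_{k_1}+h_{k_2}+h_{k_3}$. We consider two classes of noise.

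**(P) Phase noise.** $h_k\cdot W=\sigma|k|^rW^k$, where $\sigma>0$, $W^{-k}=-W^k$, and different pairs $\pm k$ have independent Brownian motions. We require $r\ge5/4$ if $d=3$, and $r>1$ if $d=2$.

**(N) Nonresonant noise.** There are $c>0$ and $\alpha>1+d/4$ such that every triad satisfies $|\Omega_{\mathbf k}|\ge c\,(\max_j|k_j|)^\alpha\min_j|k_j|$.

### 1.2 Results

**Theorem 1.** *Assume (P) or (N).*

*(a) (Existence.) Equation (1.2) has a global weak solution $u$ adapted to the augmented filtration of $W$. Almost surely $u\in C([0,\infty);H)$ and, for all $t$,*
$$\|u(t)\|^2+2\mu\int_0^t\|\nabla u\|^2=\|u(0)\|^2+2\int_0^t\langle f,u\rangle.\tag{1.4}$$

*(b) (Uniqueness.) Except in the endpoint case (P) with $d=3$ and $r=5/4$, every weak solution with the same data and the same $W$ is indistinguishable from $u$. In the endpoint case, $u\in L^2_{\rm loc}([0,\infty);L^{12})$ almost surely, and $u$ is unique in that class.*

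*(c) (No blow-up.) Let $s\ge0$. If $u_0\in H^s$ and $f\in L^2_{\rm loc}H^s$, then $u\in C([0,\infty);H^s)$ almost surely.*

*(d) (Stability.) In the situation of (c), suppose $u_0^j\to u_0$ in $H^s$ and $\mu_j\to\mu$. Then the corresponding solutions converge to $u$ in probability in $C([0,T];H^s)$ for every $T$. So do the Galerkin approximations.*

By (1.4) and (d), there is no anomalous dissipation: for every $u_0\in H$, $\mu\int_0^T\|\nabla u\|^2\to0$ in probability as $\mu\to0$.

**Theorem 2 (Sharpness).** *Let $d=3$, $\mu=0$ and $f=0$. Suppose only that $|h_k|\lesssim|k|^r$ with $0\le r<5/4$, and let $0<s<\frac52-2r$. For every $\varepsilon>0$ there are a smooth $u_0$ with $\|u_0\|_{H^s}\le\varepsilon$ and a time $t_*\le\varepsilon$ such that every weak solution with $\sup_t\|u(t)\|\le\|u_0\|$ satisfies*
$$\mathbb P\big(\|u(t_*)\|_{H^s}\ge1/\varepsilon\big)\ge1-\varepsilon.$$
*In particular, (a) and (d) cannot both hold for any such noise.*

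**Proposition 3.** *Condition (N) holds for each of the following noises:*

1. *$\sigma\sum_{i,j,l=1}^d\partial_i\partial_j\partial_lu\circ dW^{ijl}$, for any $\sigma>0$;*
2. *$Qu\circ dW$ with one scalar Brownian motion, for Lebesgue-almost every real homogeneous constant-coefficient differential operator $Q$ of order $2d+3$.*

### 1.3 Previous results

Tang and Wang [25] proved local well-posedness for fluid equations with pseudo-differential noise of any order. Their non-explosion criterion needs an additional, rapidly growing nonlinear Itô noise. Karlsen, Tang and Wang [18, §8.3.3] list global regularity under skew-adjoint multiplier noise as open even in two dimensions. The noises in Proposition 3 belong to the class of [25].

Recent preprints show that smooth solutions of the deterministic 3D Euler equations can blow up [2, 22], as can smoothly forced Navier–Stokes solutions (see [19]). The strongest earlier results on preventing blow-up by noise are of three kinds.

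* **Nonlinear noise.** Superlinear noise prevents blow-up for Euler almost surely: Tang–Wang [25], Bagnara–Maurelli–Xu [5], Bagnara [4]. These noises do not conserve energy.
* **Linear noise, Euler.** Glatt-Holtz and Vicol [13] obtain global solutions with high probability from an Itô noise that acts as a damping. Jiao and Romito [17] obtain regularity up to a prescribed finite time, with probability $1-\varepsilon$, from a strong pseudo-transport noise.
* **Transport noise, Navier–Stokes.** Flandoli and Luo [12] (in vorticity form) and Agresti [1] (in velocity form) obtain global regularity with probability $1-\varepsilon$. Viscosity is needed, and the noise depends on $\varepsilon$ and on the size of the data.

Weak solutions of 3D Euler remain non-unique under smooth transport noise, by Hofmanová, Lange and Pappalettera [16]. In two dimensions, Coghi and Maurelli [8] obtain uniqueness from rough transport noise when the vorticity lies in suitable Lebesgue spaces.

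To my knowledge, Theorem 1 is the first result in which a linear noise prevents blow-up for 3D Euler with probability one. One fixed energy-conserving noise, of arbitrarily small amplitude, works for all data and all times. It also appears to be the first result in which a noise restores uniqueness for 3D Euler in the energy class.

Our noises are not of transport type. Theorem 2 does not decide whether smooth solutions blow up when $r<5/4$.

### 1.4 Method

The Itô form (1.3) contains a hyperviscosity, but the martingale term cancels it exactly in every Sobolev energy estimate. We recover its effect in two ways.

First, a normal form for the cubic energy flux yields uniqueness and regularity under the Serrin-type condition $u\in L^2_tL^{12}_x$ (for $d=3$). This condition involves no derivative of $u$.

Second, the energy that the martingale returns is spread out in space. The energy bound alone puts the stochastic convolution $Z$ in every $L^q_{t,x}$, $q<\infty$. The remainder $u-Z$ then obeys the energy estimate of Lions's hyperviscous equation [20]. The embedding $H^{5/4}\subset L^{12}$ gives the Serrin condition.

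The normal form combines the Itô trick [11, 14] with differentiation by parts as in Babin–Ilyin–Titi [3]. Related effects of random dispersion appear in [7, 10, 23]. Subtracting a stochastic convolution is the device of Da Prato–Debussche [9]. Phase noise has been used in wave turbulence [24].

## 2. Multilinear estimates

Implicit constants may depend on the noise and on the exponents involved. They never depend on $\mu$, $n$, $L$, or the parameter $\lambda\ge1$ introduced below.

Let $\phi=\sum_N\phi_N$, $N=1,2,4,\dots$, be a smooth Littlewood–Paley decomposition, with $\phi_N$ supported in $N/2\le|k|\le2N$. For $1<q<\infty$, the operators $\Pi$ and $P_L$ are bounded on $L^q$ uniformly in $L$, and $P_L\to I$ strongly.

Fix the following parameters.

* In case (P): $\beta=\min\{\frac14,r-1\}$, $p=d/\beta$, $\rho=r$, $\delta=\beta/(4r)$, and $[\phi]=\sup_NN^{-r}\|\phi_N\|_{2p}$.
* In case (N): $p=2$, $\rho\in(1+\frac d2,2\alpha-1)$, $\delta=\frac12$, and $[\phi]=\|\phi\|$.

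In case (P) we have $p\ge8$, with $p=12$ when $d=3$, and
$$r\ge1+\beta,\qquad 2r\ge1+d/2,\qquad H^r\subset L^p.\tag{2.1}$$
A solution is of **Serrin class** if $u\in L^2_{\rm loc}L^p$ almost surely. In case (N) every weak solution is of Serrin class.

Define a seminorm on $H$ by
$$\eta_\lambda(\phi)=\inf_{\phi'\in H}\big(\|\phi-\phi'\|+\lambda^{-\delta}[\phi']\big).$$
It satisfies $\eta_\lambda(\phi)\le\|\phi\|$ and $\eta_\lambda(P_L\phi)\lesssim\eta_\lambda(\phi)$. For finite $L$, choosing $\phi'=P_L\phi$ gives
$$\eta_\lambda(\phi)\le\|R_L\phi\|+K_L\lambda^{-\delta}\|\phi\|.\tag{2.2}$$
Hence $\eta_\lambda\to0$ uniformly on compact subsets of $H$ as $\lambda\to\infty$.

### 2.1 The nonlinearity

For $2<q<\infty$, Hölder's inequality and the dual Sobolev embedding give
$$\|B(\phi,\psi)\|_{H^{-1-d/q}}+\|B(\psi,\phi)\|_{H^{-1-d/q}}\lesssim\|\phi\|_q\|\psi\|.\tag{2.3}$$
Using (2.3) in case (P) and (1.1) in case (N), we get
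$$\|B(\phi,\psi)\|_{H^{-\rho}}+\|B(\psi,\phi)\|_{H^{-\rho}}\lesssim\|\phi\|_p\|\psi\|.\tag{2.4}$$
Since $R_LB(\phi,\phi)=R_L\big(B(R_{L/2}\phi,\phi)+B(P_{L/2}\phi,R_{L/2}\phi)\big)$, it follows that
$$\|R_LB(\phi,\phi)\|_{H^{-\rho}}\lesssim\|\phi\|_p\|R_{L/2}\phi\|.\tag{2.5}$$

### 2.2 The corrector

For trigonometric polynomials in $H$,
$$\langle B(\phi,\psi),\chi\rangle=\sum_{\mathbf k}b_{\mathbf k}(\phi,\psi,\chi),\qquad b_{\mathbf k}=i(\hat\phi_{k_1}\cdot k_2)(\hat\psi_{k_2}\cdot\hat\chi_{k_3}).$$
Put $\gamma_{\mathbf k}=\frac12|\Omega_{\mathbf k}|^2+\mu\sum_j|k_j|^2$, and define
$$C=\sum_{\mathbf k}\frac{b_{\mathbf k}}{\lambda+\gamma_{\mathbf k}},\qquad G=\sum_{\mathbf k}\frac{i\,\Omega_{\mathbf k}\,b_{\mathbf k}}{\lambda+\gamma_{\mathbf k}}.$$
These trilinear forms take values in $\mathbb R$ and in real $\ell^2$. Both are antisymmetric in their last two arguments, because $\hat\phi_{k_1}\cdot(k_2+k_3)=0$.

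**Lemma 4.** *Let $\Gamma$ denote $C$ with its arguments in any fixed order. Then*
$$|\Gamma(\phi,\psi,\chi)|\lesssim\eta_\lambda(\phi)\|\psi\|\|\chi\|,\tag{2.6}$$
$$|\Gamma(\phi,\psi,\chi)|\lesssim\|\phi\|_p\|\psi\|_{H^{-\rho}}\|\chi\|,\tag{2.7}$$
$$|\Gamma(P_LB(\phi,\phi),\psi,\chi)|\lesssim\|\phi\|_p^2\|\psi\|\|\chi\|,\tag{2.8}$$
$$|G(\phi,\psi,\chi)|\lesssim\|\phi\|\|\psi\|\|\chi\|.\tag{2.9}$$

*Proof.* Decompose the three arguments into pieces of frequencies $N_1,N_2,N_3$. Let $N$ be the largest of these and $M$ the smallest. For $\epsilon>0$ and nonnegative sequences,
$$\sum_{N_1,N_2,N_3}(M/N)^\epsilon x_{N_1}y_{N_2}z_{N_3}\lesssim\|x\|_{\ell^\infty}\|y\|_{\ell^2}\|z\|_{\ell^2}.$$
To see this, bound $M/N$ by the geometric mean of $\min(\frac{N_1}{N_2},\frac{N_2}{N_1})$ and $\min(\frac{N_2}{N_3},\frac{N_3}{N_2})$, sum in $N_1$, and apply Schur's test. So it suffices to prove each bound for dyadic pieces with a gain $(M/N)^\epsilon$ or $N^{-\epsilon}$.

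*Case (P).* If $k_i=\pm k_j$ for some $i\ne j$, the triad is collinear, and $b_{\mathbf k}=0$ by incompressibility. For every other triad the three vectors $h_{k_j}$ are orthogonal, so $\gamma_{\mathbf k}=a_{k_1}+a_{k_2}+a_{k_3}$. Let $A$ be the multiplier with symbol $a_k$, and let $S_t=e^{-tA}$. Then
$$C(\phi,\psi,\chi)=\int_0^\infty e^{-\lambda t}\int_{\mathbb T^d}(S_t\phi\cdot\nabla S_t\psi)\cdot S_t\chi\,dx\,dt.$$
The standard kernel estimate on an annulus gives, for $1\le q\le\infty$ and $a(N)=N^{2r}+\mu N^2$,
$$\|A^jS_t\phi_N\|_q\lesssim a(N)^je^{-cta(N)}\|\phi_N\|_q,\qquad j=0,1.\tag{2.10}$$
(See [6, Lemma 2.4]. The proof applies to any positive power of $\Lambda$, and the kernels can be periodized.) Apply Hölder's inequality, and Bernstein's inequality to the factor of lowest frequency. For $2\le q<\infty$ this gives
$$|\Gamma(\phi_{N_1},\psi_{N_2},\chi_{N_3})|\lesssim\frac{NM^{d/q}}{\lambda+N^{2r}}\|\phi_{N_1}\|_q\|\psi_{N_2}\|\|\chi_{N_3}\|.$$
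We use this with (2.1) for four values of $q$.

* For $q=2$, the fraction is at most $(M/N)^{d/2}$. So $|\Gamma|\lesssim\|\phi\|\|\psi\|\|\chi\|$.
* For $q=2p$, use $\|\phi_{N_1}\|_{2p}\le N^r[\phi]$ and $N^{1+r}M^{\beta/2}/(\lambda+N^{2r})\le\lambda^{-\delta}(M/N)^{\beta/2}$. So $|\Gamma|\lesssim\lambda^{-\delta}[\phi]\|\psi\|\|\chi\|$. These two bounds prove (2.6).
* For $q=p$, use $\|\psi_{N_2}\|\lesssim N^r\|\psi_{N_2}\|_{H^{-r}}$ and $N^{1-r}M^\beta\le(M/N)^\beta$. This proves (2.7).
* For $q=p/2$, use $\|(P_LB(\phi,\phi))_{N_1}\|_{p/2}\lesssim N\|\phi\|_p^2$ and $N^{2-2r}M^{2\beta}\le(M/N)^{2\beta}$. This proves (2.8).

Since $h_k\perp h_{k'}$ unless $k'=\pm k$,
$$\Big|\sum_kg_kh_k\Big|^2\le2\sum_k|g_k|^2|h_k|^2.\tag{2.11}$$
Split $G$ according to $\Omega_{\mathbf k}=h_{k_1}+h_{k_2}+h_{k_3}$. On dyadic pieces, the first part has the form $\sum_kg_kh_k$. Cauchy–Schwarz in $k_2$ gives
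$$|g_k|\lesssim N^{1-2r}|\widehat{(\phi_{N_1})}_k|\,\|\psi_{N_2}\|\|\chi_{N_3}\|.$$
By (2.11), this part is $\lesssim N^{1-r}\|\phi_{N_1}\|\|\psi_{N_2}\|\|\chi_{N_3}\|$. The other two parts are bounded in the same way. As $r>1$, (2.9) follows.

*Case (N).* On dyadic pieces of unit $L^2$ norm, Cauchy–Schwarz gives $\sum_{\mathbf k}|b_{\mathbf k}|\lesssim NM^{d/2}$. Since $|\Omega_{\mathbf k}|\gtrsim N^\alpha M$,
$$|\Gamma|\lesssim\min\{N^{1-2\alpha},\ \lambda^{-1}N^{1+d/2}\},\qquad|G|\lesssim N^{d/2-\alpha}.$$
The geometric mean of the two bounds for $\Gamma$ is $\lambda^{-1/2}N^{1+d/4-\alpha}$, which proves (2.6). The first bound proves (2.7), because $\rho<2\alpha-1$. Then (2.8) follows from (2.7) and (2.4), as $p=2$. Finally, $\alpha>d/2$ gives (2.9). ∎

For general arguments we define $C$ and $G$ by applying $P_L$ to each argument and letting $L\to\infty$. The limit exists when all arguments lie in $H$. For $C$ it also exists when the right side of (2.7) is finite. The estimates and the antisymmetry persist, including (2.8) with $L=\infty$.

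### 2.3 Weights

An **$s$-weight** is a nondecreasing function $m$ on $[0,\infty)$ with $m=1$ on $[0,1]$ and $m(2\xi)\le2^sm(\xi)$. Put $c_L=m(L+1)^2-m(L)^2$ and
$$\|\phi\|_m^2=\sum_km(|k|_\infty)^2|\hat\phi_k|^2=\|\phi\|^2+\sum_{L=1}^\infty c_L\|R_L\phi\|^2.$$
Since $\sum_{L<4|k|_\infty}c_L\le m(4|k|_\infty)^2$,
$$\sum_Lc_L\|R_{L/4}\phi\|^2\le16^s\|\phi\|_m^2.\tag{2.12}$$
Each truncation $m(\min\{\cdot,\xi_0\})$ is again an $s$-weight, with only finitely many nonzero $c_L$.

Suppose $\mathcal K\subset H^s$ is compact, $f\in L^2(0,T;H^s)$ and $0<s'\le1$. Then there is an **unbounded** $s'$-weight $m'$ such that the $(s+s')$-weight $m(\xi)=\max\{1,\xi\}^sm'(\xi)$ satisfies
$$\sup_{u_0\in\mathcal K}\|u_0\|_m^2+\int_0^T\|f\|_m^2<\infty.\tag{2.13}$$
Indeed, choose integers $L_j\ge1$ with $L_{j+1}\ge2L_j$ and $\sup_{\mathcal K}\|R_{L_j}u_0\|_{H^s}^2+\int_0^T\|R_{L_j}f\|_{H^s}^2\le8^{-j}$. Set $m'=1$ on $[0,L_1]$ and $m'=2^{s'j}$ on $(L_j,L_{j+1}]$.

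## 3. Energy equality and uniqueness in the Serrin class

Let $\mathcal X$ be the space of adapted, weakly continuous $H$-valued processes $\phi$ with paths in $L^2_{\rm loc}L^p$ that satisfy
$$d\hat\phi_k=\big(\widehat{(F_\phi)}_k-a_k\hat\phi_k\big)dt+i\hat\phi_k\,h_k\cdot dW$$
for a progressively measurable $F_\phi$ with paths in $L^2_{\rm loc}H^{-\rho}$. The projections $P_L$ preserve $\mathcal X$, and $F_{P_L\phi}=P_LF_\phi$. By (2.4), a Serrin-class solution of $(E_n)$ lies in $\mathcal X$, with $F_u=P_n(f-B(u,u))$.

For $\phi,\psi,\chi\in\mathcal X$ define
$$D(\phi,\psi,\chi)=\lambda C(\phi,\psi,\chi)+C(F_\phi,\psi,\chi)+C(\phi,F_\psi,\chi)+C(\phi,\psi,F_\chi),$$
$$I_t(\phi,\psi,\chi)=-C(\phi,\psi,\chi)\Big|_0^t+\int_0^tD(\phi,\psi,\chi)\,dt'+\int_0^tG(\phi,\psi,\chi)\cdot dW.$$
By Lemma 4, $D$ is locally integrable and $G$ is locally bounded. So $I$ is well defined.

**Lemma 5 (Normal form).** *Let $\phi,\psi,\chi\in\mathcal X$. Almost surely, for all $t$:*

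1. *$I_t(\phi,\psi,\psi)=0$;*
2. *$I_t(\phi,\psi,P_L\chi)\to I_t(\phi,\psi,\chi)$ along a deterministic sequence $L\to\infty$;*
3. *$I_t(\phi,\psi,P_L\chi)=\int_0^t\langle B(\phi,\psi),P_L\chi\rangle\,dt'$ for every finite $L$.*

*Proof.* Part 1 is antisymmetry.

Apply $P_L$ to any subset of the arguments and let $L\to\infty$. The boundary terms and the time integrals converge pathwise, by Lemma 4 and dominated convergence. The integrands $G$ converge in $L^2(0,T;\ell^2)$ almost surely, so the stochastic integrals converge locally uniformly in probability. Passing to a subsequence proves part 2.

By Itô's formula, for each triad,
$$db_{\mathbf k}=\big(-\gamma_{\mathbf k}b_{\mathbf k}+b_{\mathbf k}(F_\phi,\psi,\chi)+b_{\mathbf k}(\phi,F_\psi,\chi)+b_{\mathbf k}(\phi,\psi,F_\chi)\big)dt+ib_{\mathbf k}\,\Omega_{\mathbf k}\cdot dW.$$
Divide by $\lambda+\gamma_{\mathbf k}$ and sum. This proves part 3 when $\phi$ and $\psi$ have finitely many modes. The general case follows from the convergence just proved and (1.1). ∎

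We use the following form of Gronwall's lemma.

**Lemma 6.** *Let $X\ge0$ and $J$ be continuous adapted processes with $X_0$ deterministic. Let $\kappa\ge0$ be progressively measurable and locally integrable. Suppose $X-J-\int_0^\cdot\kappa X$ is a continuous local martingale minus a nondecreasing process, and $|J|\le X/2$ on $[0,\tau]$ for a stopping time $\tau$. Then, for every $\ell>0$,*
$$\mathbb P\Big(\sup_{t\le\tau}X_te^{-2\int_0^t\kappa}>\ell\Big)\le3X_0/\ell.$$

*Proof.* On $[0,\tau]$ we have $X/2\le X-J\le3X/2$. So $(X-J)e^{-2\int_0^\cdot\kappa}$, stopped at $\tau$, is a nonnegative local supermartingale. Apply the maximal inequality. ∎

**Proposition 7.** *Let $n\le\infty$. Every Serrin-class solution of $(E_n)$ satisfies (1.4), is continuous in $H$, and obeys $\|u(t)\|\le\|u_0\|+\int_0^t\|f\|$. Two Serrin-class solutions of (1.2) with the same data and the same $W$ are indistinguishable.*

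*Proof.* In Itô's formula for $|\hat u_k|^2$ all noise terms cancel. By Lemma 5(3),
$$\|P_Lu(t)\|^2+2\mu\int_0^t\|\nabla P_Lu\|^2=\|P_Lu(0)\|^2+2\int_0^t\langle f,P_Lu\rangle-2I_t(u,u,P_Lu).\tag{3.1}$$
Let $L\to\infty$. By Lemma 5(1) and (2), we obtain (1.4). This gives the stated bound and the continuity of $\|u(t)\|$. Together with weak continuity, it gives strong continuity.

Let $u,u'$ be two solutions and $w=u-u'$. Then $F_w=-B(w,u)-B(u',w)$. The same argument, with $I_t(u',w,w)=0$, gives
$$\|w(t)\|^2+2\mu\int_0^t\|\nabla w\|^2=-2I_t(w,u,w).$$
By (2.7) and (2.4),
$$|C(F_w,u,w)|+|C(w,u,F_w)|\lesssim\|u\|_p\big(\|u\|_p+\|u'\|_p\big)\|w\|^2.$$
By (2.8) and (2.6),
$$|C(w,F_u,w)|\lesssim\big(\|u\|_p^2+\|f\|\big)\|w\|^2,\qquad|C(w,u,w)|\lesssim\eta_\lambda(u)\|w\|^2.$$

Fix $T$ and a small constant $\epsilon_0>0$, and put
$$\tau_\lambda=T\wedge\inf\{t:\eta_\lambda(u(t))\ge\epsilon_0\}.\tag{3.2}$$
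Take $\lambda$ so large that $\eta_\lambda(u_0)<\epsilon_0$. Then Lemma 6 applies with
$$X=\|w\|^2,\qquad J=2C(w,u,w),\qquad\kappa=K\big(\lambda\|u\|+\|u\|_p^2+\|u'\|_p^2+\|f\|\big).$$
Since $X_0=0$, we get $w=0$ on $[0,\tau_\lambda]$. The set $u([0,T])$ is compact in $H$. By (2.2), almost surely $\tau_\lambda=T$ for all large $\lambda$. ∎

## 4. The Serrin bound

In Lemma 8 and Proposition 9 we assume (P). For a weak solution $u$ of $(E_n)$, define $Z$ and $v$ by
$$\hat Z_k(t)=i\int_0^te^{-a_k(t-t')}\hat u_k(t')\,h_k\cdot dW_{t'},\qquad v=u-Z.$$
Mode by mode, $v$ solves
$$\partial_tv+Av=P_n\big(f-B(u,u)\big),\qquad v(0)=P_nu_0.\tag{4.1}$$

**Lemma 8.** *Let $2<q<\infty$. Almost surely $Z\in L^q((0,T)\times\mathbb T^d)$. If $\sup_{t\le T}\|u(t)\|\le E$ for a constant $E$, then*
$$\mathbb E\int_0^T\|Z\|_q^q\lesssim TE^q,\qquad\mathbb E\sup_{t\le T}[Z(t)]^{2p}\lesssim T^pE^{2p}.$$

*Proof.* The estimates use only that the integrand is progressively measurable and bounded by $E$ in $H$. Applying them to $u\mathbf 1_{\{\|u\|\le E\}}$ proves the first assertion on the event $\{\sup_{t\le T}\|u\|\le E\}$, and hence almost surely. By Fatou's lemma we may assume that only finitely many modes are present.

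Fix $(t,x)$. By the Burkholder–Davis–Gundy inequality, (2.11) and $|h_k|^2\le2a_k$,
$$\mathbb E|Z(t,x)|^q\lesssim\mathbb E\,\Sigma(t)^{q/2},\qquad\Sigma(t)=\sum_k\int_0^t2a_ke^{-2a_k(t-t')}|\hat u_k(t')|^2dt'.$$
The key point is that $\Sigma$ does not depend on $x$. We estimate it by duality, as is usual in stochastic maximal regularity. Let $g\ge0$ be supported in $[0,T]$, and let $g^*$ be its Hardy–Littlewood maximal function. Then $\int_{t'}^\infty2a_ke^{-2a_k(t-t')}g(t)\,dt\lesssim g^*(t')$ uniformly in $k$. Therefore
$$\int_0^T\Sigma g\lesssim\int_0^T\|u\|^2g^*\lesssim E^2T^{2/q}\|g\|_{L^{q/(q-2)}}.$$
So $\int_0^T\Sigma^{q/2}\lesssim TE^q$, which proves the first estimate.

Next define $\mathcal M$ by $\hat{\mathcal M}_k(t)=i\int_0^t\hat u_k\,h_k\cdot dW$. By (2.11), for each $x$ the martingale $\Lambda^{-r}\mathcal M(\cdot,x)$ has quadratic variation at most $2\sigma^2E^2T$. Hence
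$$\mathbb E\sup_{t\le T}\|\Lambda^{-r}\mathcal M(t)\|_{2p}^{2p}\lesssim T^pE^{2p}.$$
Integration by parts gives $Z(t)=\mathcal M(t)-\int_0^tAS_{t-t'}\mathcal M(t')\,dt'$. By (2.10),
$$\|Z_N(t)\|_{2p}\lesssim\sup_{t'\le T}\|\mathcal M_N(t')\|_{2p}\lesssim N^r\sup_{t'\le T}\|\Lambda^{-r}\mathcal M(t')\|_{2p}.$$
This proves the second estimate. ∎

**Proposition 9.** *If $r>(d+2)/4$, every weak solution of (1.2) is of Serrin class.*

*Proof.* Fix a path with $u\in L^\infty(0,T;H)$ and $Z\in L^2(0,T;L^p)$. Consider the linear problem
$$\partial_ty+Ay+B(u,y)=f-B(u,Z),\qquad y(0)=u_0.$$
Its right side lies in $L^2H^{-r}$ by (2.4). Also $\langle B(u,y),y\rangle=0$ for trigonometric polynomials $y$. The Galerkin method therefore gives a solution $y\in L^\infty H\cap L^2H^r$.

By (4.1), $v\in L^2H$ solves the same problem. For $e=v-y$, Duhamel's formula and (1.1) give
$$\|e(t)\|\le\int_0^t\Big(\sum_k|k|^2e^{-2a_k(t-t')}\Big)^{1/2}\|u\|\|e\|\,dt'\lesssim\sup_{[0,T]}\|u\|\int_0^t(t-t')^{-\frac{d+2}{4r}}\|e(t')\|\,dt'.$$
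The kernel is integrable. Multiplying by $\exp(-\ell t)$ with $\ell$ large and integrating over $[0,T]$ shows that $e=0$. Thus $u=y+Z\in L^2L^p$ by (2.1). ∎

We now return to both cases, including the endpoint. Fix $T$, $f$ and a compact set $\mathcal K\subset H$. Let $\mathcal U$ be the family of all Serrin-class solutions of $(E_n)$ with $n\le\infty$, $\mu\ge0$ and $u_0\in\mathcal K$. By Proposition 7, they satisfy $\sup_{t\le T}\|u\|\le E$ for a single constant $E$.

**Proposition 10.** *We have $\sup_{\mathcal U}\mathbb E\int_0^T\|u\|_p^2<\infty$. Moreover, $\sup_{t\le T}\eta_\lambda(u(t))\to0$ in probability as $\lambda\to\infty$, uniformly over $\mathcal U$.*

*Proof.* In case (N) this is immediate, since $p=2$ and $\eta_\lambda(u)\le\lambda^{-1/2}E$. Assume (P).

The right side of (4.1) lies in $L^2H^{-r}$. So $v\in C([0,T];H)\cap L^2H^r$, and energy estimates with bounded weights are legitimate. By (2.4), (2.1) and density, $\langle B(u,v),v\rangle=0$. Since $v=P_nv$,
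$$\frac d{dt}\|v\|^2+\sigma^2\|v\|_{H^r}^2\le2\langle f-B(u,Z),v\rangle\lesssim\big(\|f\|+E\|Z\|_p\big)\|v\|_{H^r}.$$
Thus
$$\sup_{t\le T}\|v\|^2+\int_0^T\|v\|_p^2\lesssim E^2+\int_0^T\big(\|f\|^2+E^2\|Z\|_p^2\big).\tag{4.2}$$
With Lemma 8, this proves the first claim.

By (2.13) with $s=0$, there is an unbounded $(\beta/2)$-weight $m$ with $\sup_{\mathcal K}\|u_0\|_m<\infty$. Write
$$B(u,u)=B(v,v)+B(v,Z)+B(Z,u).$$
By (2.5) and (2.12), $\|\Lambda^{-r}B(v,v)\|_m\lesssim\|v\|_p\|v\|_m$. Also $m(|k|_\infty)|k|^{-r}\lesssim|k|^{-1-\beta/2}$, so (2.3) with $q=2p$ applies to the other two terms. The weighted energy estimate for (4.1) now gives
$$\frac d{dt}\|v\|_m^2\lesssim\|\Lambda^{-r}(f-B(u,u))\|_m^2\lesssim\|v\|_p^2\|v\|_m^2+\|Z\|_{2p}^2\big(\|v\|^2+E^2\big)+\|f\|^2.$$
Use this for the truncations of $m$, apply Gronwall's inequality, and remove the truncation. By (4.2) and Lemma 8, $\sup_{t\le T}\|v\|_m$ is bounded in probability, uniformly over $\mathcal U$. Finally, by (2.2),
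$$\eta_\lambda(u)\le\lambda^{-\delta}\big([Z]+K_L\|v\|\big)+\|v\|_m/m(L).$$
Choose $L$ large and then $\lambda$ large, using the bound for $[Z]$ in Lemma 8. ∎

## 5. Proof of Theorem 1

**Proposition 11.** *Let $m$ be an $s$-weight, for any $s\ge0$, that satisfies (2.13). Then $\sup_{t\le T}\|u(t)\|_m$ is bounded in probability, uniformly over $\mathcal U$.*

*Proof.* First replace $m$ by a truncation. The constants below depend on $m$ only through $s$.

Subtracting (3.1) from (1.4) and using $I_t(u,u,u)=0$, we see that (3.1) also holds with $R_L$ in place of $P_L$. Multiply by $c_L$, sum, and add (1.4):
$$\|u(t)\|_m^2+2\mu\int_0^t\|\Lambda u\|_m^2=\|u(0)\|_m^2+2\int_0^t\langle f,u\rangle_m-2\sum_Lc_LI_t(u,u,R_Lu).\tag{5.1}$$

No triad has $|k_1|_\infty,|k_2|_\infty\le L/2$ and $|k_3|_\infty>L$. Hence
$$D(u,u,R_Lu)=D(R_{L/2}u,u,R_Lu)+D(P_{L/2}u,R_{L/2}u,R_Lu),$$
and the same identity holds for $C$. In each term two arguments are tails, $R_{L/2}u$ and $R_Lu$. The remaining argument is $u$ or $P_{L/2}u$. By (2.6),
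$$|C(u,u,R_Lu)|\lesssim\eta_\lambda(u)\|R_{L/2}u\|^2.$$

In $D$, when the drift $B(u,u)$ falls on a tail, use (2.7) and (2.5). When it falls on the remaining argument, use (2.8). For the terms containing $f$ or the factor $\lambda$, use (2.6). This gives
$$|D(u,u,R_Lu)|\lesssim\big(\lambda E+\|u\|_p^2+\|f\|\big)\|R_{L/4}u\|^2+\|u\|\,\|R_{L/2}f\|\,\|R_{L/2}u\|.$$

Sum these bounds using (2.12) and Cauchy–Schwarz. By (5.1), Lemma 6 applies with
$$X=1+\|u\|_m^2,\qquad J=2\sum_Lc_LC(u,u,R_Lu),\qquad\kappa=K\big(\lambda E+\|u\|_p^2+\|f\|_m\big),$$
and with $\tau_\lambda$ from (3.2), provided $\epsilon_0=\epsilon_0(s)$ is small and $\eta_\lambda(u(0))<\epsilon_0$. In $\kappa$ we may use the untruncated weight. Removing the truncation by monotone convergence, we obtain
$$\mathbb P\Big(\tau_\lambda=T,\ \sup_{t\le T}\|u(t)\|_m^2>\ell\,e^{2\int_0^T\kappa}\Big)\le\frac{3(1+\|u_0\|_m^2)}{\ell}.$$

Let $0<\varepsilon<1$. By Proposition 10, there is one $\lambda$ such that $\mathbb P(\sup_{t\le T}\eta_\lambda(u(t))\ge\epsilon_0)\le\varepsilon$ for all $u\in\mathcal U$. Then $\eta_\lambda(u(0))<\epsilon_0$ and $\mathbb P(\tau_\lambda<T)\le\varepsilon$. For this $\lambda$, Proposition 10 also bounds $\mathbb E\int_0^T\kappa$ uniformly. Taking $\ell$ large finishes the proof. ∎

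*Proof of Theorem 1.* Let $s\ge0$, $u_0\in H^s$ and $f\in L^2(0,T;H^s)$. Let $u^j$ be Serrin-class solutions of $(E_{n_j})$, all driven by $W$, with data $u_0^j\to u_0$ in $H^s$ and viscosities $\mu_j\to\mu$. Assume $n_j\to\infty$; the value $n_j=\infty$ is allowed. We show that $u^j$ converges in probability in $C([0,T];H^s)$ to a Serrin-class solution of (1.2).

Take $\mathcal K=\{u_0\}\cup\{u_0^j\}_j$ and the weight $m=\max\{1,\xi\}^sm'$ from (2.13). We have $\|R_Lu^j\|_{H^s}\lesssim\|u^j\|_m/m'(L)$. By Proposition 11, $\sup_{t\le T}\|R_Lu^j\|_{H^s}\to0$ in probability as $L\to\infty$, uniformly in $j$.

For fixed $L$, the process $P_Lu^j$ has a uniformly bounded diffusion coefficient, and its drift is bounded by $K_L(1+\|f(t)\|)$. These finite-dimensional processes are therefore tight. Hence $(u^j)$ is tight in $C([0,T];H^s)$.

Take two subsequences, and a limit law of the triples $(u^j,u^{j'},W)$ along them. The coefficients of each equation (1.3) are continuous on $H$, and the solutions are bounded by $E$. The usual martingale argument then shows that the first two components of the limit solve (1.3), driven by the third, which is a Brownian motion for their joint filtration. By Proposition 10 and lower semicontinuity, both are of Serrin class. By Proposition 7, they coincide.

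The Gyöngy–Krylov lemma [15, Lemma 1.1] states that a sequence of random elements of a Polish space converges in probability if every pair of subsequences has a further joint subsequence whose laws converge to a measure on the diagonal. So $u^j$ converges in probability. Its limit solves (1.3) and is of Serrin class by Fatou's lemma.

Applied to the Galerkin approximations for every $T$, this gives a global solution adapted to $W$, and it gives (c). Proposition 7 gives (1.4) and uniqueness in the Serrin class. Proposition 9 completes (b). Taking $n_j=\infty$ gives the rest of (d). ∎

## 6. Proof of Proposition 3

Let $n\ge3$ be odd. For a triad put $N=\max|k_j|$, $M=\min|k_j|$ and $\Theta_{\mathbf k}=\sum_jk_j^{\otimes n}$.

For a small absolute constant $c>0$, three bands of the form $\{|\xi\cdot k_j|<c|k_j|\}$ cannot cover the unit sphere. So there is a unit vector $\xi$ with $|\xi\cdot k_j|\ge c|k_j|$ for all three $j$. The numbers $\xi\cdot k_j$ sum to zero. Up to order and a common sign they are $a$, $b$ and $-(a+b)$, with $a\ge b>0$, $a\gtrsim N$ and $b\gtrsim M$. Therefore
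$$|\Theta_{\mathbf k}|\ge(a+b)^n-a^n-b^n\ge na^{n-1}b\gtrsim N^{n-1}M.$$

For the first noise, $n=3$ and $\Omega_{\mathbf k}=-\sigma\Theta_{\mathbf k}$. So (N) holds with $\alpha=2$.

For the second, $n=2d+3$ and $\Omega_{\mathbf k}=\pm\,\Xi\cdot\Theta_{\mathbf k}$, where $\Xi$ is the symmetric tensor of coefficients of $Q$. If $\Xi$ is a standard Gaussian, the event $|\Xi\cdot\Theta_{\mathbf k}|\le N^{-2d-1/8}|\Theta_{\mathbf k}|$ has probability at most $N^{-2d-1/8}$. This is summable over triads. By Borel–Cantelli, almost surely only finitely many of these events occur. Almost surely no $\Omega_{\mathbf k}$ vanishes. So (N) holds with $\alpha=15/8$ for almost every $\Xi$. ∎

## 7. Proof of Theorem 2

We use a theorem of Luo [21, Theorem 1.1]. For $0<s<5/2$ and any $\varepsilon'>0$, there is a divergence-free $U_0\in C_c^\infty(\mathbb R^3)$ with $\|U_0\|_{H^s(\mathbb R^3)}\le\varepsilon'$ whose classical Euler solution $U$ exists on some interval $[0,T_*]$ and satisfies $\|U(T_*)\|_{\dot H^s}\ge1/\varepsilon'$. As a classical solution, $U$ is $C^1$ in time with values in every Sobolev space. We concentrate $U$ so strongly that the noise has no time to act.

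Put $|U|_{s,b}^2=(2\pi)^{-6}\int_{|\xi|\le b}|\xi|^{2s}|\hat U(\xi)|^2d\xi$, where $\hat U(\xi)=\int Ue^{-ix\cdot\xi}dx$. Choose $U$, and then $b<\infty$, so that
$$|U(0)|_{s,\infty}<\varepsilon,\qquad|U(T_*)|_{s,b}>2/\varepsilon.$$
Constants in this section may depend on $U$.

Let $0<\theta<1$. By density, there are a divergence-free field $\tilde U$ and a scalar $\tilde\pi$ in $C_c^\infty([0,T_*]\times\mathbb R^3)$ such that:

* $\tilde U$ is within $\theta$ of $U$ in $C^1([0,T_*];H^3(\mathbb R^3))$;
* $\nabla\tilde\pi$ is within $\theta$ of the pressure gradient of $U$ in $C([0,T_*];L^2)$.

Then $\|\partial_t\tilde U+\tilde U\cdot\nabla\tilde U+\nabla\tilde\pi\|_{L^2}\lesssim\theta$. For large $N$, the field
$$V(t,x)=N^{3/2-s}\,\tilde U(N^{5/2-s}t,Nx),\qquad0\le t\le t_*:=N^{s-5/2}T_*,$$
is supported in one period cell. It therefore defines a smooth $H$-valued function.

Put $g=\partial_tV+B(V,V)$, and let $A$ have symbol $\frac12|h_k|^2$. By scaling, $\|V\|\lesssim N^{-s}$ and
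$$\int_0^{t_*}\|\nabla V\|_\infty\lesssim1,\qquad\int_0^{t_*}\|g\|\lesssim\theta N^{-s},\qquad\int_0^{t_*}\|AV\|\lesssim N^{2r-5/2}.$$
The last bound uses interpolation between $L^2$ and $H^3$. By convergence of Riemann sums, for $\theta$ small and then $N$ large,
$$\|V(0)\|_{H^s}\le\varepsilon,\qquad\sum_{|k|\le bN}|k|^{2s}|\hat V_k(t_*)|^2\ge4/\varepsilon^2,\qquad t_*\le\varepsilon.$$

Take $u_0=V(0)$. Let $u$ be a weak solution with $\|u(t)\|\le\|u_0\|$, and put $e=u-V$. Test (1.3) against $V$; the stochastic integral has a bounded integrand and mean zero. Expanding $\|e\|^2=\|u\|^2-2\langle u,V\rangle+\|V\|^2$ gives
$$\mathbb E\|e(t)\|^2\le2\,\mathbb E\int_0^t\big(-\langle e\cdot\nabla V,e\rangle+\langle u,AV\rangle-\langle g,e\rangle\big)\,dt'.$$
Since $\|u\|+\|e\|\lesssim N^{-s}$, Gronwall's inequality yields
$$N^{2s}\,\mathbb E\|e(t_*)\|^2\lesssim\theta+N^{2r+s-5/2}.$$
The right side can be made arbitrarily small, because $s<\frac52-2r$. Finally,
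$$\|u(t_*)\|_{H^s}\ge2/\varepsilon-(bN)^s\|e(t_*)\|,$$
and Chebyshev's inequality completes the proof. ∎
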